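# Arctic curves for vertex models of arbitrary spin: a Tangent Method for bound paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the free energy and the arctic curve of the integrable spin-$\ell/2$ vertex models with domain wall boundary conditions, for every $\ell\ge2$. The case $\ell=2$ is the nineteen-vertex model of Zamolodchikov and Fateev. The paths of these models bind into bundles of $\ell$, and we prove a version of the tangent method in which many bundles are displaced at once. The boundary one-point function is controlled by a block LU decomposition. The curve is the envelope of an explicit family of lines.

## 1. Introduction

Rigid boundary conditions may force a lattice model to freeze in macroscopic parts of its domain. The frontier of these parts is called the *arctic curve*, after the circle found for domino tilings of the Aztec diamond [JPS]. Beyond free fermions, the reference case is the six-vertex model with domain wall boundary conditions (DWBC). Its free energy is known rigorously [BL], and its arctic curve was predicted in [CP, CPZ]. The prediction was proved by Aggarwal at the ice point [Ag], and recently in [AE] for all weights $a,b\le c$. See also [Bu] for the limit shape.

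The *tangent method* of Colomo and Sportiello [CS] recovers an arctic curve from the cost of displacing one end of the outermost path. Di Francesco and Guitter [DG] carried it out for non-intersecting paths with arbitrary starting points. Their key observation is that the displacement alters a single column of a determinant, so that its cost is read off the last pivot of an LU decomposition. The resulting lines have the arctic curve as their envelope.

In the present paper, we apply this idea to the higher spin versions of the six-vertex model [ZF, KRS], where an edge may carry up to $\ell$ paths. Their DWBC partition function was written as a determinant by Caradoc, Foda and Kitanine [CFK]. To our knowledge, neither its growth rate nor the arctic curve has been obtained for any $\ell\ge2$, even heuristically. There are two obstacles:

- The determinant involves a non-symmetric matrix weight, so the log-gas representation used for $\ell=1$ is lost.
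- The paths attract each other and travel in bundles of $\ell$, the strings of the Bethe ansatz [KR]. A single path is then the wrong probe, and the monotone couplings of [Ag] are not at hand.

The weights depend on a spectral parameter $u\in(0,1)$ and on a function $s(x)$, equal to $\sin\eta x$, $x$ or $\sinh\eta x$. We set $\vartheta(x)=\sin\pi x$ in the first two cases. In the third, $\vartheta(x)=\theta_1(\pi x)$ with nome $e^{-\pi^2/\eta}$. For $|x|<1$, define
$$
b(x)=\prod_{i,j=1}^{\ell}|s(x+i-j)|,\qquad \Theta(x)=\frac{b(x)}{|\vartheta(x)|^\ell},\qquad \chi(x)=\log\frac{\Theta(x)}{\Theta(0)} .
$$
The function $\chi$ is even and analytic. Put $\alpha(x)=\chi(x)-\chi(1-x)$ for $0<x<1$.

Our main result is that the free energy per vertex is $\chi(u)$, and that the southeast portion of the arctic curve is the envelope of the lines
$$
\boxed{\ \alpha'(t')\,X+\alpha'(t)\,Y=\chi'(t)+\chi'(t'),\qquad t,t'>0,\quad t+t'=1-u.\ }\tag{1.1}
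$$
Here $X$ and $Y$ are the rescaled distances to the right and bottom sides of the square. The other three portions follow by symmetry.

Precisely, in a square of size $n$, all the paths of rank between a large constant and a small multiple of $n$ follow this curve, with overwhelming probability. This identifies the frozen region up to a bounded number of paths; we do not prove that these first few paths cannot stray into it. The result requires positive weights. We check positivity for all spins when $s(x)=x$ or $\sinh\eta x$, and in a range of $\eta$ when $s(x)=\sin\eta x$.

We borrow several further ideas. Displacing several paths at once is studied in [DR]. Comparing squares of different sizes is, as far as we know, due to Sportiello, under the name of entropic tangent method. The Laplace transform of the Izergin kernel comes from [ZJ], and the reduction of several inhomogeneous rows to a smaller determinant is used in [GL].

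The paper is organized as follows. Section 2 defines the model and computes its free energy. Section 3 bounds the one-point function, and Section 4 evaluates the weight of the outer paths when the inner ones are given. Section 5 combines these estimates into the arctic curve theorem. Examples are given in Section 6 and final comments in Section 7.

## 2. Definition of the model and partition function

### 2.1. Paths with multiple occupancy

Fix $\ell\ge2$. Each edge of an $n\times n$ grid carries a label in $\{0,\dots,\ell\}$. A vertex of type $(i,j\to i',j')$ has labels $i$ on its left, $j$ below, $i'$ on its right and $j'$ above, with $i+j=i'+j'$. The DWBC put the label $\ell$ on the left and top boundary edges, and $0$ on the other boundary edges.

A configuration splits uniquely into $\ell n$ north-east paths that may share edges but do not cross. We number them $\gamma_1,\dots,\gamma_{\ell n}$, starting from the southeast corner. The path $\gamma_j$ enters in the $\lceil j/\ell\rceil$-th row from the bottom and exits in the $\lceil j/\ell\rceil$-th column from the right.

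We rescale the grid to the unit square, with coordinates $(X,Y)$ as in (1.1). We write $\mathcal K$ for the set of monotone curves from $(1,0)$ to $(0,1)$. It is compact for the Hausdorff distance.

### 2.2. Integrable weights

There are three regimes:

| regime | $s(x)$ | $q$ | range |
|---|---|---|---|
| critical | $\sin\eta x$ | $e^{\mathrm i\eta}$ | $0<\eta<\pi/\ell$ |
| isotropic | $x$ | $1$ | |
| massive | $\sinh\eta x$ | $e^{-\eta}$ | $\eta>0$ |

Let $V$ be the spin-$\ell/2$ module of $U_q(\mathfrak{sl}_2)$, with its standard orthonormal basis $|0\rangle,\dots,|\ell\rangle$. Let $P_J$ be the projector on the spin $J$ component of $V\otimes V$. The fused R-matrix [KRS, Ji] and the vertex weights are
$$
\check R_u=\sum_{J=0}^{\ell}r_J(u)P_J,\qquad r_J(u)=\prod_{m=J+1}^{\ell}\frac{s(m+u)}{s(m-u)},
$$
$$
R_u(i,j\to i',j')=(-1)^{i-j'}q^{\pm u(i-i')}\langle j',i'|\check R_u|i,j\rangle .
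$$
The sign in the exponent is the one leading to the principal gradation. At roots of unity the weights are defined by continuity. We use the following standard properties [KRS, Ji, KR, CFK].

**(R1)** The weights are real, and the empty vertex has weight $1$. As matrices $(i,j)\mapsto(j',i')$, they obey the Yang–Baxter equation
$$R^{12}_uR^{23}_vR^{12}_{v-u}=R^{23}_{v-u}R^{12}_vR^{23}_u .$$

**(R2)** Going straight through an empty line has weight
$$
d_j(u):=R_u(j,0\to j,0)=\prod_{i=0}^{j-1}\frac{s(u+i)}{s(\ell-u-i)} .
$$

**(R3)** The weights are invariant under reflection in either diagonal, and under replacing each label $m$ by $\ell-m$. Moreover,
$$R_u(i,j\to i',j')=d_\ell(u)\,R_{1-u}(\ell-i',j\to\ell-i,j').$$

**(R4)** Give the vertex in row $a$ and column $a'$ the parameter $u_a-\nu_{a'}$. The DWBC partition function $Z$ is then, up to sign, that of the six-vertex model of size $\ell n$ with parameters $u_a+i$ and $\nu_{a'}+j$, $0\le i,j<\ell$. Izergin's formula [Iz] gives
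$$
|Z|=C^n\,\frac{\prod_{a,a'}b(u_a-\nu_{a'})}{\prod_{a<a'}b(u_a-u_{a'})\,b(\nu_a-\nu_{a'})}\ \Big|\det\big(\Phi(u_a-\nu_{a'})\big)_{a,a'}\Big| .\tag{2.1}
$$
Here $C$ depends only on $\ell$ and $\eta$, and $\Phi(x)$ is the $\ell\times\ell$ block with entries $\varphi(x+i-j)$, where
$$\varphi(x)=\frac{s'(x)}{s(x)}-\frac{s'(x-1)}{s(x-1)} .$$

We write $Z_n$ for the partition function when all vertices have parameter $u$. From Section 3 on, we assume:

**(P)** For every $u\in(0,1)$, all the weights $R_u(i,j\to i',j')$ with $i+j=i'+j'$ are positive.

**Proposition 2.1.** *For every $\ell$, condition (P) holds in the isotropic and massive regimes, and in the critical regime for $\eta$ small enough.*

*Proof.* Let $\mathsf C$ be the Casimir operator of $V\otimes V$. We normalize its eigenvalues to $(J+\frac12)^2$ in the isotropic case and to $\cosh\eta(2J+1)$ in the massive case. On each sector of fixed $i+j$, it is a Jacobi matrix whose off-diagonal entries become negative once the sign $(-1)^{i-j'}$ is included. Hence $e^{-t\mathsf C}$ has positive entries in each sector for $t>0$. It suffices to write $\check R_u$ as a positive mixture of these matrices.

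Up to a positive factor independent of $J$, the eigenvalue $r_J(u)$ equals, in the two cases respectively,
$$
\frac{\Gamma(J+1-u)}{\Gamma(J+1+u)}=\frac1{\Gamma(2u)}\int_0^\infty e^{-(J+\frac12)z}\big(2\sinh\tfrac z2\big)^{2u-1}dz,
$$
$$
y^u\,\frac{(yq^{1+2u};q^2)_\infty}{(yq^{1-2u};q^2)_\infty}=\sum_{m\ge0}\frac{(q^{4u};q^2)_m}{(q^2;q^2)_m}\,q^{m(1-2u)}y^{m+u},\qquad y=q^{2J+1}.
$$
These are positive mixtures of $e^{-z\sqrt{\mathsf C}}$ and of $e^{-z\,\mathrm{arccosh}\,\mathsf C}$, with $z>0$. Both functions are Laplace transforms in $\mathsf C$ of positive densities, which settles these two regimes.

At $u=0$, the matrix $\check R_u$ is the identity. The integral above shows that the off-diagonal isotropic weights, divided by $u$, have positive limits as $u\to0$. By analyticity in $(\eta,u)$, positivity on $0<u\le\frac12$ persists for small $\eta$. Property (R3) then covers $\frac12\le u<1$. ∎

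We record some elementary facts. Comparing the factors of $b(x)$ and $b(1-x)$ gives
$$
\alpha(x)=\log d_\ell(x),\qquad \alpha'(x)=\sum_{i=0}^{\ell-1}\frac{s'(0)\,s(\ell)}{s(x+i)\,s(\ell-x-i)} .\tag{2.2}
$$
Thus $\alpha'$ is positive, strictly log-convex and symmetric about $\frac12$. Since $s(x)/s(\ell-x)$ increases on $(0,\ell)$, we also have
$$
d_j \text{ is strictly increasing for } j\ge1,\qquad d_j\,d_{\ell-j}<d_\ell\ \text{ for }0<j<\ell .\tag{2.3}
$$

### 2.3. Partition function

We compare the block determinant (2.1) with a scalar one that factorizes. Let $\lambda$ be the Lebesgue measure, except in the massive regime, where it is $2\eta$ times the counting measure on $2\eta\mathbb Z$. Let $\omega(z)=1/(1+e^z)$. From now on $C$ denotes constants that may change from line to line.

**Lemma 2.2.** *For $0<x<1$ we have $\Phi(x)=\int e^{xz}\,\Omega(z)\,\omega(z)\,d\lambda(z)$, where the real matrix $\Omega(z)$ satisfies:*

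1. *$\|\Omega(z)\|\le C$, and $\xi^T\Omega(z)\xi\ge|\xi|^2/C$ for all $\xi\in\mathbb R^\ell$;*
2. *$\Omega(z)=\Omega_0+\Omega_1e^{-\delta_0z}+O(e^{-z/2})$ for all $z$, with constant matrices $\Omega_0,\Omega_1$ and $0<\delta_0<\frac12$.*

*Proof.* In the critical regime, set $\kappa=\pi/\eta>\ell$ and $E(z)=1/(1-e^{\kappa z})$. Otherwise, let $E(z)$ be $1$, $\frac12$ or $0$ for $z<0$, $z=0$ or $z>0$ respectively. For $0<|x|<\ell$,
$$
\frac{s'(x)}{s(x)}=\int e^{xz}\big(E(z)-\mathbf 1_{x<0}\big)\,d\lambda(z),
$$
as a principal value in the critical case. Hence $\omega\,\Omega_{ij}=F_{i-j}$, where for $m\ge1$
$$
F_0=E+e^{-z}(1-E),\qquad F_m=e^{mz}(1-e^{-z})E,\qquad F_{-m}=e^{-mz}(1-e^{-z})(E-1).
$$

All these functions are locally bounded, and $F_m\le0$ for $m\ne0$. Each row or column sum of $(F_{i-j})$ telescopes to
$$e^{mz}\big(E+e^{-\ell z}(1-E)\big)$$
for some $0\le m<\ell$, and this is locally bounded away from zero. So $\Omega+\Omega^T$ is strictly diagonally dominant with positive diagonal, uniformly on compact sets.

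As $z\to\pm\infty$, $\Omega$ tends to a bidiagonal matrix with $1$ on the diagonal and $-1$ on one adjacent diagonal. The symmetric part of this limit is half the Cartan matrix $A_\ell$, which is positive definite. This proves (1).

As $z\to+\infty$, the corrections to the limit are $O(e^{-z})$, except for one multiple of $e^{-(\kappa-\ell)z}$ in the critical case. If $\kappa-\ell<\frac12$ we take $\delta_0=\kappa-\ell$, and otherwise $\Omega_1=0$. For $z<0$ the bound in (2) is automatic. ∎

Let $d\mu=e^{uz}\omega\,d\lambda$, with scalar product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. Let $p_m=z^m/m!+\cdots$ be its orthogonal polynomials. Put
$$
e_v(z)=e^{(v-u)z},\qquad r=\frac{\vartheta'(0)}{\vartheta(u)},\qquad \rho(v)=\frac{\vartheta(v-u)}{\vartheta(v)} .
$$

**Lemma 2.3.** *We have $C^{-1}r^m\le\|p_m\|\le Cr^m$ and $|\langle e_v,p_m\rangle|\le C|\rho(v)|^m\|p_m\|$, uniformly for $v$ in compact subsets of $(0,1)$.*

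*Proof.* Let $\tilde\vartheta(x)=\theta_4(\pi x)/\theta_4(0)$ in the massive regime, and $\tilde\vartheta=1$ otherwise. It is bounded above and below on $\mathbb R$. We have
$$\varphi_0(x):=\int e^{xz}\omega\,d\lambda=\vartheta'(0)\,\frac{\tilde\vartheta(x)}{\vartheta(x)} .$$
In the massive case this follows from Poisson summation and a comparison of periods and poles. The Cauchy–Frobenius determinant reads
$$
\det\big(\varphi_0(u_a-\nu_{a'})\big)_{m\times m}=\tilde\vartheta\Big(\sum_a(u_a-\nu_a)\Big)\vartheta'(0)^m\,\frac{\prod_{a<a'}\vartheta(u_a-u_{a'})\vartheta(\nu_{a'}-\nu_a)}{\prod_{a,a'}\vartheta(u_a-\nu_{a'})} .
$$

Letting $u_a\to u$ and $\nu_a\to0$ gives $\prod_{i<m}\|p_i\|^2=\tilde\vartheta(mu)\,r^{m^2}$, which is the first claim. In size $m+1$, we keep the last row parameter equal to $v$ and obtain
$$
|\langle e_v,p_m\rangle|=\frac{\tilde\vartheta(mu+v)}{\tilde\vartheta(mu)}\,\frac{\vartheta'(0)}{\vartheta(v)}\,r^m|\rho(v)|^m .\qquad∎
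$$

**Theorem 2.4.** *In all three regimes, with or without (P),*
$$\log|Z_n|=n^2\chi(u)+O(n).$$

*Proof.* On $\mathbb R^\ell$-valued functions, consider the bilinear form $\mathcal B(f,g)=\int f^T\Omega g\,d\mu$. It is bounded and coercive by Lemma 2.2. In the homogeneous limit, (2.1) becomes
$$
|Z_n|=C^n\,b(u)^{n^2}b_0^{-n(n-1)}|\tau_n|,\qquad b_0=\Theta(0)\vartheta'(0)^\ell .
$$
Here $\tau_n$ is the determinant of $\mathcal B$ in the basis $\epsilon_az^m/m!$, $m<n$, where $(\epsilon_a)$ is the standard basis of $\mathbb R^\ell$.

We perform a block LU decomposition. By coercivity there is a unique $Q_{m,a}=p_m\epsilon_a+(\text{degree}<m)$ such that $\mathcal B(f,Q_{m,a})=0$ whenever $\deg f<m$. From $\mathcal B(Q_{m,a},Q_{m,a})=\mathcal B(p_m\epsilon_a,Q_{m,a})$ we get
$$
\|Q_{m,a}\|\le C\|p_m\|\le Cr^m .\tag{2.4}
$$

The $m$-th pivot is the block $T_m=(\mathcal B(Q_{m,a},Q_{m,a'}))_{a,a'}$. Since $\|\sum_a\xi_aQ_{m,a}\|\ge|\xi|\,\|p_m\|$, all singular values of $T_m$ lie between $C^{-1}r^{2m}$ and $Cr^{2m}$. Therefore
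$$
|\tau_{m+1}/\tau_m|=|\det T_m|=r^{2\ell m}e^{O(1)} .\tag{2.5}
$$
Hence $|\tau_n|=r^{\ell n^2}e^{O(n)}$. We conclude with $b(u)r^\ell/b_0=e^{\chi(u)}$. ∎

## 3. Tangent method and one-point function

From now on, (P) holds and $u\in(0,1)$ is fixed. We displace the $k$ outermost bundles by giving the $k$ bottom rows a larger parameter $v$. This rewards the bundles for running further along these rows. We call $Z_n(v)$ the resulting partition function, so that $Z_n(v)/Z_n$ is a $k$-row version of the generating function of the boundary one-point function.

All asymptotic statements refer to the limit
$$
k\to\infty,\qquad k/n\to0 .\tag{3.1}
$$
In this limit, errors $O(n)$ and $O(k^2)$ are both $o(kn)$.

### 3.1. Two inequalities for row operators

Let $B_j(v)$ be the transfer operator of one row of parameter $v$, acting upward, with label $j$ at its left end and $0$ at its right end. Set $A=B_0$ and $B=B_\ell$. With $|0\rangle$ the empty state, define
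$$
\Psi_v=B(v)^k|0\rangle,\qquad \beta(v)=\alpha(1+u-v)=-\alpha(v-u).
$$
Inequalities between vectors are understood entrywise.

**Lemma 3.1.**

*(a) For $u<v<1$, we have $A(u)\Psi_v\le e^{k\beta(v)}\Psi_v$.*

*(b) Let $v\le v_1,\dots,v_k$ lie in a fixed compact subset of $(0,1)$. If the state $\mathbf x$ has no path in the first $m$ columns, then*
$$
\Psi_v(\mathbf x)\le C^{k^2}e^{-m\sum_a(\alpha(v_a)-\alpha(v))}\,\langle\mathbf x|B(v_k)\cdots B(v_1)|0\rangle .
$$

*Proof.* Attach a crossing of parameter $v-u$ to the right end of two rows, and move it to the left end by (R1). This gives
$$
B(v)A(u)=e^{-\beta(v)}A(u)B(v)+\sum_{j=1}^{\ell}R_{v-u}(\ell,0\to\ell-j,j)\,B_j(u)B_{\ell-j}(v).\tag{3.2}
$$
By (P), $A(u)B(v)\le e^{\beta(v)}B(v)A(u)$. Iterating and using $A(u)|0\rangle=|0\rangle$ proves (a).

For (b), compare the two weights of the same configuration of $k$ rows. At most $2k^2\ell$ vertices have a non-empty vertical edge, and they account for the factor $C^{k^2}$. Every other vertex has a weight $d_j$, which does not decrease with the parameter, by (2.3). In the first $m$ columns, conservation forces all horizontal labels to be $\ell$, so these vertices have weight $d_\ell=e^\alpha$. ∎

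### 3.2. One-point function

**Theorem 3.2.** *For $u<v<1$, in the limit (3.1),*
$$
\log\frac{Z_n(v)}{Z_n}\le kn\big(\chi(v)-\chi(u)-\chi(v-u)+o(1)\big).
$$

*Proof.* Take $\varepsilon>0$ so small that $I=[v+\varepsilon,v+2\varepsilon]$ lies in $(u,1)$ and avoids $(1+u)/2$. By Lemma 3.1(b), we may replace the $k$ parameters $v$ by $v_a=v+\varepsilon+a\varepsilon/k$, at the cost of a factor $C^{k^2}$.

In (2.1), this changes only $k$ block rows of $\tau_n$: the last $k$ monomials are replaced by the functions $e_{v_a}$. We apply the same LU decomposition, that is, we use the $Q_{m,j}$ as column functions. The new determinant is
$$
\tau'_n=\pm\,\tau_{n-k}\,\det\big(\mathcal B(e_{v_a}\epsilon_i,Q_{m,j})\big).
$$
The last factor has size $k\ell$, with $1\le a\le k$ and $n-k\le m<n$. We claim that
$$
|\mathcal B(e_w\epsilon_i,Q_{m,j})|\le C\,r^m\rho(w)^m\qquad(w\in I).\tag{3.3}
$$
The function $\vartheta$ is strictly log-concave on $(0,1)$ and symmetric about $\frac12$. So $\rho$ increases on $(u,1)$ and equals $1$ at $(1+u)/2$.

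*The case $w<(1+u)/2$.* Here $e_w\in L^2(\mu)$. By the orthogonality of $Q_{m,j}$, we may subtract from $e_w$ its projection on the polynomials of degree $<m$. Polynomials are dense in $L^2(\mu)$, because $\mu$ has exponential moments. By Lemma 2.3, the remainder has norm at most $C\rho(w)^m$. With (2.4), this gives (3.3).

*The case $w>(1+u)/2$.* We split $\Omega$ as in Lemma 2.2(2). The last term contributes at most $C\|e_{w-1/2}\|\,\|Q_{m,j}\|$, and the first norm is bounded because $0<2w-1-u<1$.

The other two terms are combinations of products $\langle e_{w'},P\rangle$, where $P$ is a component of $Q_{m,j}$ and $w'\in\{w,w-\delta_0\}$. As $u/2\le w'\le w$, we have $|\rho(w')|\le\rho(w)$. Expanding $P$ on $p_0,\dots,p_m$ and using Lemma 2.3 together with $\rho(w)>1$, we find
$$|\langle e_{w'},P\rangle|\le C\rho(w)^m\|P\|.$$
This proves (3.3).

We now expand the determinant of size $k\ell$ and use (2.5), which yields
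$$
|\tau_n'/\tau_n|\le e^{O(k^2)}\prod_a\big(\rho(v_a)/r\big)^{\ell n}.
$$
Since $\prod_{a<a'}|v_a-v_{a'}|\ge e^{-Ck^2}$, the prefactors in (2.1) have ratio at most
$$
e^{O(k^2)}\prod_a\Big(\frac{b(v_a)\,b_0}{b(u)\,b(v_a-u)}\Big)^n .
$$
The product of these two bounds is
$$\exp\Big(n\sum_a\big[\chi(v_a)-\chi(u)-\chi(v_a-u)\big]+O(k^2)\Big).$$
It remains to let $\varepsilon\to0$ after taking the limit (3.1). ∎

## 4. The weight of the outer paths

### 4.1. A single bundle

Consider $\ell$ paths in an otherwise empty lattice of parameter $u$. Let $G(x,y)$ be their partition function when they all start on one vertical edge, and all end on the vertical edge $x$ columns to the right and $y$ rows higher.

**Lemma 4.1.** *Let $u<v<1$ and $\varepsilon>0$. There are integers $x\ge0$ and $y\ge1$ such that*
$$
\Big|\frac xy+\frac{\beta'(v)}{\alpha'(v)}\Big|<\varepsilon,\qquad G(x,y)\ge e^{\alpha(v)x+\beta(v)y-\varepsilon y}.
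$$

*Proof.* Lemma 3.1(a) with $k=1$ gives $G(x,y)\le e^{\alpha(w)x+\beta(w)y}$ for every $w\in(u,1)$. Consider
$$
\Sigma=\sum_{x,y}G(x,y)\,e^{-\alpha(v)x-\beta(v)y}.
$$
Taking $w$ slightly above or below $v$ shows that the terms violating the first inequality of the lemma have a finite sum. The remaining terms are $O(y)$ in number for each $y$. So it suffices to prove that $\Sigma=\infty$.

We use all the columns in $\mathbb Z$, and denote states by $\mathbf x=(x_1\le\dots\le x_\ell)$. Let $A(\mathbf x,\mathbf x')$ be the weight of a row of parameter $u$ leading from $\mathbf x$ to $\mathbf x'$. Put
$$\psi(\mathbf x)=e^{-M\alpha(v)}\langle\mathbf x|B(v)|0\rangle,$$
where the row starts at column $-M$. This does not depend on $M$ for $M$ large.

Apply (3.2) to $|0\rangle$ and take the entry $\mathbf x'$. In a term with $j\ge1$, and to the left of $\mathbf x'$, the two rows together carry $\ell$ paths. The number $i\ge1$ carried by the upper row changes at most $\ell$ times. Every other column has weight $d_i(u)d_{\ell-i}(v)$, which is less than $d_\ell(v)$ by (2.3). After multiplication by $e^{-M\alpha(v)}$, these terms therefore vanish as $M\to\infty$, and
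$$
\sum_{\mathbf x}\psi(\mathbf x)A(\mathbf x,\mathbf x')=e^{\beta(v)}\psi(\mathbf x').
$$

By (R3), $A(\mathbf x,\mathbf x')=A(-\mathbf x',-\mathbf x)$. Hence
$$
p(\mathbf x,\mathbf x')=e^{-\beta(v)}A(\mathbf x,\mathbf x')\,\frac{\psi(-\mathbf x')}{\psi(-\mathbf x)}
$$
is a Markov kernel that commutes with translations. It has the invariant measure
$$
\psi(\mathbf x)\psi(-\mathbf x)\le C\prod_{j=1}^{\ell-1}\Big(\frac{d_j(v)\,d_{\ell-j}(v)}{d_\ell(v)}\Big)^{x_{j+1}-x_j}.
$$
By (2.3), this measure is finite modulo translations, which expresses the binding of the paths. The state $x_1=\dots=x_\ell$ has positive mass, so it is recurrent modulo translations. The expected number of returns to it is exactly $\Sigma$. ∎

### 4.2. Many bundles around an obstacle

In a configuration of size $N+k$, we call the first $k\ell$ paths the *shell*. The remaining paths form a DWBC configuration $\sigma$ of size $N$, which we call the *core*. Let $\Gamma\in\mathcal K$ be the outermost path of the core, rescaled in the core's own square.

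Give the $k$ bottom rows the parameter $v$. Let $W_k(\sigma,v)$ be the total weight of the configurations with core $\sigma$, divided by the weight $\mathrm{wt}(\sigma)$ of the core alone. Then
$$
Z_{N+k}(v)=\sum_\sigma \mathrm{wt}(\sigma)\,W_k(\sigma,v).\tag{4.1}
$$

For $u<w<1$, define
$$
L_w(X,Y)=\alpha'(w)X-\beta'(w)Y=\alpha'(w)X+\alpha'(1+u-w)Y,\qquad D_\Gamma(w)=\min_\Gamma L_w .
$$
The strict log-convexity and the symmetry of $\alpha'$ show that
$$
-\alpha'(w)/\beta'(w)\ \text{ has a positive derivative in } w.\tag{4.2}
$$
Also $0\le D_\Gamma\le\min(\alpha',-\beta')\le C$. Integrals of $D_\Gamma$ are therefore continuous in $\Gamma\in\mathcal K$.

**Theorem 4.2.** *Let $u\le v<1$. As $k\to\infty$ and $k/N\to0$, uniformly in $\sigma$,*
$$
\log W_k(\sigma,v)=kN\Big(\alpha(u)+\alpha(v)+\int_v^1D_\Gamma(w)\,dw+o(1)\Big).
$$

*Proof of the upper bound.* A vertex used by both the shell and the core lies on $\Gamma$, which has fewer than $2N$ vertices. Up to a factor $C^N=e^{o(kN)}$, we may thus weigh each shell as if the core were absent. This is where $k\to\infty$ is needed. By Lemma 3.1(b) and the continuity of the right-hand side in $v$, we may assume $v>u$.

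Fix $v=v_0<\dots<v_h<1$. Write $\Delta\alpha_a=\alpha(v_{a+1})-\alpha(v_a)$, and likewise $\Delta\beta_a$. For $0\le a<h$, let $(X_a,Y_a)$ be a vertex of $\Gamma$ minimizing $\Delta\alpha_aX-\Delta\beta_aY$. By (4.2), $Y_0\le\dots\le Y_{h-1}$. Set $Y_{-1}=0$ and $Y_h=1$.

The state above the $k$ bottom rows is $\Psi_{v_0}$, and we propagate it upward by Lemma 3.1(a). Just above the row of $(X_a,Y_a)$, every path of the shell lies weakly to the right of that vertex. There we discard all other states and use Lemma 3.1(b) to replace $\Psi_{v_a}$ by
$$C^{k^2}e^{-kN\Delta\alpha_a(1-X_a)}\Psi_{v_{a+1}}.$$
At the top, the shell fills the last $k$ columns. The corresponding entry of $\Psi_{v_h}$ is at most $C^{k^2}e^{kN\alpha(v_h)}$. Up to $o(1)$, we obtain
$$
\begin{aligned}
\frac{\log W_k}{kN}&\le\alpha(v_h)+\sum_{a=0}^h\beta(v_a)(Y_a-Y_{a-1})-\sum_{a<h}\Delta\alpha_a(1-X_a)\\
&=\alpha(v)+\beta(v_h)+\sum_{a<h}\min_\Gamma\int_{v_a}^{v_{a+1}}L_w\,dw .
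\end{aligned}
$$
As the mesh tends to $0$, the last sum tends to $\int_v^{v_h}D_\Gamma$, uniformly in $\Gamma$. Finally we let $v_h\to1$ and use $\beta(1)=\alpha(u)$.

*Proof of the lower bound.* By compactness, we may assume that the outer paths of the cores converge to some $\Gamma\in\mathcal K$. Fix $\delta>0$ and $v=v_0<v_1<\dots<v_h<v_{h+1}=1$. Consider the convex polygon
$$
\{(X,Y)\in[0,1]^2:\ L_{v_a}(X,Y)\ge D_\Gamma(v_a)-\delta\ \text{ for }1\le a\le h\}.
$$
Let $\Pi\in\mathcal K$ be its southeast boundary. It consists, in this order, of:

- a piece of the bottom side, of positive length;
- oblique segments on level lines of $L_{v_1},\dots,L_{v_h}$, some possibly reduced to a point;
- a piece of the right side, of positive length.

The oblique segments are at positive distance from $\Gamma$. Denote their successive ends by $(X_a,Y_a)$, $0\le a\le h$, so that $Y_0=0$ and $X_h=0$.

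We send $k$ vertex-disjoint bundles along $\Pi$. Each first runs in its own bottom row, with weight $e^{\alpha(v)}$ per column. Each finishes in its own column to the right of the core, with weight $e^{\alpha(u)}$ per row.

Along the $a$-th oblique segment, we repeat the block $(x,y)$ given by Lemma 4.1 for $v_a$, with $\varepsilon$ small. A block is confined to a rectangle of fixed size. So $k$ copies of this chain of blocks, shifted horizontally by multiples of a constant, are disjoint. They stay within $O(\varepsilon)+o(1)$ of the oblique part of $\Pi$, and hence avoid the core.

We stop the chain $O(\varepsilon N)$ columns before the right side. From there, the $i$-th bundle moves up $i$ rows and then right to its final column. All the junctions together cost at most $e^{O(k^2)+O(\varepsilon kN)}$. Letting $\varepsilon\to0$, we get
$$
\begin{aligned}
\liminf\frac{\log W_k}{kN}\ge{}&\alpha(v)(1-X_0)+\alpha(u)(1-Y_h)\\
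&+\sum_{a=1}^h\big[\alpha(v_a)(X_{a-1}-X_a)+\beta(v_a)(Y_a-Y_{a-1})\big].
\end{aligned}
$$

For $v_a<w<v_{a+1}$, the form $L_w$ is minimized on $\Pi$ at $(X_a,Y_a)$. By summation by parts, the right-hand side equals $\alpha(u)+\alpha(v)+\int_v^1D_\Pi$.

On $[v_1,v_h]$ we have $D_\Pi\ge D_\Gamma-\delta-o(1)$ as the mesh tends to $0$, and $D_\Pi\ge0$ elsewhere. We conclude by letting the mesh and $\delta$ tend to $0$, and then $v_1\to v$ and $v_h\to1$. ∎

## 5. Asymptotic analysis and arctic curve

For $t,t'>0$ with $t+t'=1-u$, put
$$
D=\chi'(t)+\chi'(t'),\qquad \dot D=\chi''(t)-\chi''(t'),\qquad \mathcal J=\alpha'(t')\alpha''(t)+\alpha'(t)\alpha''(t').
$$
By (4.2), $\mathcal J\ne0$. The envelope of the lines (1.1) is
$$
X(t)=\frac{\alpha''(t)\,D-\alpha'(t)\,\dot D}{\mathcal J},\qquad Y(t)=\frac{\alpha''(t')\,D+\alpha'(t')\,\dot D}{\mathcal J}.\tag{5.1}
$$
Since $\alpha'(t)\sim1/t$ as $t\to0$, its endpoints are $(X_*,0)$ and $(0,X_*)$, where
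$$X_*=\chi'(1-u)/\alpha'(u).$$
Let $\mathcal A$ be this arc, completed along the bottom and right sides up to $(1,0)$ and $(0,1)$.

**Theorem 5.1.** *Assume (P), and let $\ell\ge2$ and $0<u<1$. The arc (5.1) is strictly convex and bounds a region of positive area in the southeast corner. For every $\delta>0$, there exist $K$ and $c>0$ such that*
$$
\mathbb P\big(\operatorname{dist}(\gamma_j,\mathcal A)>\delta\big)\le e^{-cjn}\qquad\text{for all $n$ and all }K\le j\le cn .
$$

*Proof.* Set $D_*(v)=\chi'(v-u)+\chi'(1-v)$. With $t=v-u$, the line (1.1) reads $L_v=D_*(v)$. We have
$$
\int_u^vD_*=\chi(v-u)+\chi(1-u)-\chi(1-v),\qquad\int_u^1D_*=2\chi(1-u).
$$

*Step 1: three inequalities.* We work in the limit (3.1). Let $\sigma$ be the core of size $n-k$ of a random configuration, and $\Gamma$ its outer path. The law of $\sigma$ is $\mathrm{wt}(\sigma)W_k(\sigma,u)/Z_n$. By (4.1),
$$
\mathbb E\,\frac{W_k(\sigma,v)}{W_k(\sigma,u)}=\frac{Z_n(v)}{Z_n},\qquad \mathbb E\,\frac{W_{2k}(\sigma,u)}{W_k(\sigma,u)}=\frac{Z_{n+k}}{Z_n}.
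$$

Fix $v\in(u,1)$ and $\varepsilon>0$. We apply Markov's inequality to both ratios. Theorem 4.2 evaluates the ratios, and Theorems 3.2 and 2.4 bound their expectations. Outside an event of probability at most $2e^{-\varepsilon kn}$, we find
$$
\alpha(v)-\alpha(u)-\int_u^vD_\Gamma\le\chi(v)-\chi(u)-\chi(v-u)+\varepsilon+o(1),
$$
$$
2\alpha(u)+\int_u^1D_\Gamma\le2\chi(u)+\varepsilon+o(1).
$$
Since $\alpha(x)=\chi(x)-\chi(1-x)$, for large $n$ these give
$$
\int_u^v(D_\Gamma-D_*)\ge-2\varepsilon,\qquad\int_u^1(D_\Gamma-D_*)\le2\varepsilon .
$$

The reflection $X\leftrightarrow Y$ preserves the measure, by (R3). It exchanges $L_w$ with $L_{1+u-w}$, and $D_*$ is invariant under $w\mapsto1+u-w$. The first inequality, applied to the reflected configuration at $1+u-v$, therefore gives
$$\int_v^1(D_\Gamma-D_*)\ge-2\varepsilon .$$
Combining the three, for large $n$,
$$
\mathbb P\Big(\Big|\int_u^v(D_\Gamma-D_*)\Big|>4\varepsilon\Big)\le3e^{-\varepsilon kn}.\tag{5.2}
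$$

*Step 2: the envelope.* By (5.2) and the compactness of $\mathcal K$, some $\Gamma\in\mathcal K$ satisfies $D_\Gamma=D_*$. We show that any such curve equals $\mathcal A$.

Let $z\in\Gamma$ minimize $L_v$. The smooth function $w\mapsto L_w(z)-D_*(w)$ is non-negative and vanishes at $v$. Its derivative at $v$ therefore vanishes too, and these two equations say that $z$ is the point (5.1) with $t=v-u$.

So $\Gamma$ contains the whole arc. Each line (1.1) is a supporting line of $\Gamma$ and touches it at a single point, which gives strict convexity. The arc ends on the bottom and right sides, so monotonicity forces the rest of $\Gamma$ to run along these sides. Thus $\Gamma=\mathcal A$.

If the region between $\mathcal A$ and the corner had zero area, $D_*$ would vanish identically. This is impossible, because $\chi'(t)+\chi'(1-u-t)$ is analytic on $(0,1)$ and has a pole at $t=1$.

*Step 3: concentration.* The curves of $\mathcal K$ at distance at least $\delta$ from $\mathcal A$ form a compact set. By Step 2, each of them has $\int_u^v(D_\Gamma-D_*)\ne0$ for some $v$. Hence there exist $\varepsilon>0$ and finitely many values of $v$, depending only on $\delta$, such that the events in (5.2) cover this set.

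The path $\gamma_j$ lies between $\gamma_{k\ell+1}$ and $\gamma_{(k+1)\ell+1}$, where $k=\lfloor(j-1)/\ell\rfloor$. So for each $\delta>0$ there is $c_0>0$ such that
$$\mathbb P(\operatorname{dist}(\gamma_j,\mathcal A)>\delta)\le e^{-c_0jn}$$
eventually, along every sequence with $j\to\infty$ and $j/n\to0$. If no pair $(K,c)$ were suitable in the theorem, letting $K\to\infty$ and $c\to0$ would produce a sequence contradicting this. ∎

**Remark 5.2.** With probability exponentially close to $1$, at most $K$ paths go further than $O(\delta)$ beyond $\mathcal A$. The corner region thus contains only $O(n)$ non-empty vertices, out of order $n^2$. On the other hand, a number of paths proportional to $n$ passes within $\delta$ of every point of $\mathcal A$. The arc is therefore exactly the boundary of the macroscopically frozen corner.

**Remark 5.3.** By (R3), the northwest portion is the image of (5.1) under a half-turn. The southwest and northeast portions are obtained by a reflection, with $u$ replaced by $1-u$. Adjacent portions meet, because $\chi'(u)+\chi'(1-u)=\alpha'(u)$.

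## 6. Examples

### 6.1. A check at spin $1/2$

Setting $\ell=1$ in (1.1) in the massive regime reproduces the family of lines (4.8)–(4.9) of [CPZ]. For $\ell=1$, $\eta=\pi/2$ and $u=\frac12$, we have $\chi(x)=-\log\cos(\pi x/2)$, and (1.1) gives the tangents to the arctic circle.

### 6.2. The nineteen-vertex model

For $\ell=2$, the weights multiplied by $s(1-u)s(2-u)$ are as follows, up to the symmetries (R3).

| vertex | weight |
|---|---|
| $(0,0\to0,0)$ | $s(1-u)s(2-u)$ |
| $(1,0\to1,0)$ | $s(u)s(1-u)$ |
| $(2,0\to2,0)$ | $s(u)s(1+u)$ |
| $(1,0\to0,1)$ | $s(1-u)s(2)$ |
| $(2,0\to1,1)$ | $s(u)s(2)$ |
| $(2,0\to0,2)$ | $s(1)s(2)$ |
| $(1,1\to1,1)$ | $s(1)s(2)-s(u)s(1-u)$ |

In the critical regime, (P) holds exactly when $\cos\eta>(\sqrt2-1)/2$.

In the isotropic regime,
$$
\lim_{n\to\infty}Z_n^{1/n^2}=(1-u^2)\Big(\frac{\pi u}{\sin\pi u}\Big)^2 .
$$
At $u=\frac12$, the arctic curve touches the sides at their midpoints. It crosses the diagonal at
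$$
X=Y=\frac{\chi'(1/4)}{\alpha'(1/4)}=\frac{392-105\pi}{352}\approx0.1765 .
$$

### 6.3. Large spin

In the isotropic regime, the product formula for the sine gives
$$
\chi(x)=-\sum_{m\ge1}\min(m,\ell)\,\log\Big(1-\frac{x^2}{m^2}\Big).
$$
For fixed $x\in(0,1)$ and $\ell\to\infty$, we have $\chi'(x)=2x\log\ell+O(1)$ and $\alpha'(x)=2\log\ell+O(1)$. The chord of the arc and its tangent at $t=t'$ both approach the line $X+Y=1-u$. By convexity, the frozen corner tends to a triangle, at the rate $O(1/\log\ell)$.

## 7. Conclusion

We have obtained the free energy of the domain-wall vertex models of every spin, and their arctic curves under the positivity condition (P). Both are governed by the single function $\chi$.

Only an upper bound on the one-point function was needed. The block LU decomposition provides it, through a comparison with a scalar Cauchy determinant. The matching bounds come from probing the same core in three ways: through the rows, through the columns, and by enlarging the square.

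Two questions remain. The first is whether one can take $K=1$ in Theorem 5.1. Our estimates have errors of order $n$ in the exponent, which is also the cost of a single stray path, so they cannot decide this. The second is the exact range of validity of (P) in the critical regime for $\ell\ge3$.
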